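\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\def\tr{{\rm tr}}
\def\diag{{\rm diag}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\renewcommand{\hat}{\widehat}
\renewcommand{\tilde}{\widetilde}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{defn}{Definition}
\newtheorem{rmk}{Remark}

\title{Optimal principal component analysis of a quantum state for every spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Quantum principal component analysis (PCA) asks for a classical description of the leading $k$-dimensional eigenspace of a state on $\C^d$, given $n$ copies of that state. A basic question is how the attainable error depends on the eigenvalues $\alpha_1\ge\cdots\ge\alpha_d$. We determine the minimax risk up to a factor of $4$, for all $n$, $d$, $k$ and every spectrum with $\alpha_k>\alpha_{k+1}$. The upper bound is attained by Keyl's measurement, which does not use the spectrum, while the lower bound applies to all collective measurements, even when the spectrum is known. In particular, the expected sum of squared sines of the principal angles never exceeds $(n+1)^{-1}\sum_{i\le k<j}\alpha_i/(\alpha_i-\alpha_j)^2$, and the leading constant is optimal. The proof compares the measurement with the insertion of one letter into a random word. We also give an application to low-rank approximation without an eigengap. For $2\le k\le d/2$ and states whose eigenvalues beyond the $k$th sum to at most $\eta_0$, the number of copies needed to come within $\varepsilon$ of the best rank-$k$ fidelity is of exact order $kd/\varepsilon+k^2\eta_0/\varepsilon^2$.
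\end{abstract}

\section{Introduction}

Principal component analysis (PCA) summarizes a mixed quantum state by the few eigenvectors that carry most of its weight. Let $\rho$ be a state on $\C^d$, i.e., a positive semidefinite matrix of trace one, with spectral decomposition
\[
\rho=\sum_{i=1}^d\alpha_i\gamma_i\gamma_i^*,\qquad \alpha_1\ge\cdots\ge\alpha_d\ge0 .
\]
Fix $1\le k<d$. For a sequence $z$ we write $z_{\le k}=z_1+\cdots+z_k$. Let $\eta=1-\alpha_{\le k}$ be the tail weight and $\Delta=\alpha_k-\alpha_{k+1}$ the eigengap. The target of PCA is the projector $P_k=\sum_{i\le k}\gamma_i\gamma_i^*$. The data are $n\ge1$ copies of $\rho$, and an {\it estimator} is a measurement (POVM) on $\rho^{\otimes n}$ whose outcome is a rank-$k$ orthogonal projector $\tilde P$. We use the two losses
\begin{equation}\label{losses}
\cL(\tilde P)=\tr\{(I-P_k)\tilde P\}=\tfrac12\|\tilde P-P_k\|_F^2,
\qquad
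\cR(\tilde P)=\alpha_{\le k}-\tr(\rho\tilde P).
\end{equation}
The {\it subspace loss} $\cL$ is the sum of the squared sines of the principal angles, and it is well defined when $\Delta>0$. The {\it excess loss} $\cR$ is the weight lost by using $\tilde P$ in place of $P_k$, and it needs no gap.

The estimation of the whole state is well understood. For states of rank $k$, $O(kd/\varepsilon^2)$ copies suffice in trace distance (O'Donnell and Wright, 2016), and $\Theta(kd/\varepsilon)$ copies are needed in infidelity (Haah et al., 2017; Yuen, 2023; Pelecanos, Spilecki and Wright, 2025). For PCA of an arbitrary state, O'Donnell and Wright (2016) show that the measurement of Keyl (2006) comes within $O(\sqrt{kd/n})$ of the best rank-$k$ approximation in trace distance. O'Donnell and Wright (2017) treat the squared Hellinger distance, and obtain the excess error
\begin{equation}\label{ow}
O\Big(L\,\frac{kd}{n}+L\,k\sqrt{\frac{\eta}{n}}\Big),\qquad L=\min\{k,\ln n\}.
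\end{equation}
Pelecanos, Spilecki, Tang and Wright (2026) revisit PCA with an estimator based on random purification.

Bounds of this type concern the worst case over a class of spectra, and they do not tell us how hard a given spectrum is. Spectrum-dependent constants are provided by quantum local asymptotic normality (Kahn and Gu\c{t}\u{a}, 2009), but only for a fixed state as $n\to\infty$. Gap-dependent results are also available for purity amplification (Li et al., 2026; Scharnhorst, Spilecki and Wright, 2026), where the output is a quantum copy of an eigenvector rather than a classical description. To our knowledge, the finite-sample risk of quantum PCA at a general spectrum has not been determined.

In this paper, we determine it. We show that Keyl's estimator $\hat P_k$ satisfies
\begin{equation}\label{headline}
E\cL(\hat P_k)\le\frac1{n+1}\sum_{i\le k<j}\frac{\alpha_i}{(\alpha_i-\alpha_j)^2},
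\qquad
E\cR(\hat P_k)\le\frac1{n+1}\sum_{i\le k<j}\frac{\alpha_i}{\alpha_i-\alpha_j},
\end{equation}
with no remainder term and no condition on $n$. Neither constant can be improved by any measurement. A truncated form of the first sum gives the minimax subspace risk within a factor of $4$ in every regime, including those in which the eigenspace cannot be estimated consistently. As an application, we show that (\ref{ow}) holds without the factor $L$, and that both of the remaining terms are necessary.

The article proceeds as follows. Section~2 derives the error bounds for Keyl's measurement, and Section~3 establishes their optimality. Section~4 gives the application to low-rank approximation, and Section~5 contains a discussion. The proofs are collected in the Appendix.

\section{Keyl's Measurement for Quantum PCA}

\subsection{Review of Schur sampling and Keyl's measurement}\label{sec.review}

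We use standard facts on representations and tableaux, for which we refer to Goodman and Wallach (2009) and Fulton (1997). All partitions have at most $d$ rows. Schur--Weyl duality gives
\[
(\C^d)^{\otimes n}=\bigoplus_{\lambda\vdash n}\cP_\lambda\otimes\cQ_\lambda ,
\]
where $\cP_\lambda$ is an irreducible module of the symmetric group, of dimension $f_\lambda$, and $\cQ_\lambda$ is the irreducible $U(d)$-module of highest weight $\lambda$, of dimension $D_\lambda$. With $\ell_i=\lambda_i+d-i$,
\begin{equation}\label{dims}
f_\lambda=n!\,\frac{\prod_{i<j}(\ell_i-\ell_j)}{\prod_i\ell_i!},
\qquad
D_\lambda=\prod_{i<j}\frac{\ell_i-\ell_j}{j-i}.
\end{equation}
Let $\Pi_\lambda$ be the projector onto $\cP_\lambda\otimes\cQ_\lambda$. Measuring $\rho^{\otimes n}$ with $\{\Pi_\lambda\}$ returns $\lambda$ with probability $f_\lambda s_\lambda(\alpha)$, where $s_\lambda$ is the Schur polynomial.

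Keyl's measurement refines this measurement. Let $\xi_\lambda$ be a unit highest weight vector of $\cQ_\lambda$, and let $dU$ be the Haar probability measure on $U(d)$. The outcome is a pair $(\lambda,U)$, and the POVM is
\[
M(\lambda,dU)=D_\lambda\,U^{\otimes n}\big(I_{\cP_\lambda}\otimes\xi_\lambda\xi_\lambda^*\big)(U^*)^{\otimes n}\,dU .
\]
The first $k$ columns of $U$ serve as the sample principal components. That is,
\[
\hat P_k=UJ_kU^*,\qquad J_k=\diag(1,\ldots,1,0,\ldots,0)\ \text{of rank }k .
\]
The measurement depends on neither $\alpha$ nor $k$.

The statistic $\lambda_{\le k}$ overestimates $n\alpha_{\le k}$. Its mean and its bias are
\[
G_n(\alpha)=\sum_{\lambda\vdash n}f_\lambda s_\lambda(\alpha)\lambda_{\le k},
\qquad
\cE_n(\alpha)=G_n(\alpha)-n\alpha_{\le k}.
\]
We need the following known properties. Part (i) is Theorem~1.13 of O'Donnell and Wright (2017), with the monotonicity extended to tied eigenvalues by continuity. Part (ii) follows from Theorem~1.11 of O'Donnell and Wright (2016).

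\begin{thm}[O'Donnell and Wright, 2016, 2017]\label{thm.ow}
Let $\alpha$ and $\beta$ be sorted probability vectors.
\begin{enumerate}
\item[(i)] $\cE_n(\alpha)$ is nondecreasing in $n$. If $\alpha_k>\alpha_{k+1}$, then
\[
\cE_n(\alpha)\le\cE_\infty(\alpha):=\sum_{i\le k<j}\frac{\alpha_j}{\alpha_i-\alpha_j}.
\]
If the $\alpha_i$ are distinct, then $\cE_n(\alpha)\to\cE_\infty(\alpha)$ as $n\to\infty$.
\item[(ii)] If $\beta$ majorizes $\alpha$, then $G_n(\alpha)\le G_n(\beta)$.
\end{enumerate}
\end{thm}

\subsection{Error bounds for the sample eigenspace}

Theorem~\ref{thm.ow} concerns eigenvalues only. Our first result shows that the same bias controls the error of the eigenvectors.

\begin{thm}\label{thm.excess}
Let $b_n=k(d-k)+\cE_{n+1}(\alpha)$. For every state $\rho$,
\begin{equation}\label{excess.main}
E\cR(\hat P_k)\le\frac{\alpha_{\le k}\,b_n}{(n+1)\alpha_{\le k}+b_n}\le\frac{b_n}{n+1}.
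\end{equation}
Consequently,
\begin{equation}\label{excess.gapfree}
E\cR(\hat P_k)\le\frac{k(d-k)}{n+1}+2k\sqrt{\frac{\eta}{n+1}} .
\end{equation}
If $\Delta>0$, then also $E\cR(\hat P_k)\le b/(n+1)$, where $b=\sum_{i\le k<j}\alpha_i/(\alpha_i-\alpha_j)$.
\end{thm}

\noindent The two parts of $b_n$ have different origins.
\begin{itemize}
\item The term $k(d-k)$ counts the complex parameters of a $k$-dimensional subspace. It is the only term when $\rho$ has rank at most $k$. For a pure state and $k=1$, the first bound in (\ref{excess.main}) is $(d-1)/(n+d)$, which is the exact optimal risk (Hayashi, 1998).
\item The term $\cE_{n+1}(\alpha)$ is the cost of separating the leading eigenvalues from the tail. It is large when eigenvalues on the two sides of the cut are close, but it never exceeds $2k\sqrt{(n+1)\eta}$.
\end{itemize}

Since $\cR\ge\Delta\cL$, Theorem~\ref{thm.excess} also bounds the subspace loss. That bound is not sharp, because it charges the smallest gap to every direction. The next result treats each tail eigenvector separately.

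\begin{thm}\label{thm.leak}
For every state $\rho$ and every $j>k$ with $\alpha_j<\alpha_k$,
\[
E\big(\gamma_j^*\hat P_k\gamma_j\big)\le\frac1{n+1}\sum_{i\le k}\frac{\alpha_i}{(\alpha_i-\alpha_j)^2}.
\]
\end{thm}

\noindent Summing over $j$ gives the first inequality in (\ref{headline}). The sum on the right-hand side is $\partial\cE_\infty/\partial\alpha_j$, but the theorem does not follow from $\cE_n\le\cE_\infty$, since an inequality cannot be differentiated. We bound $(n+1)E(\gamma_j^*\hat P_k\gamma_j)$ by the expected number of places at which inserting the letter $j$ into a random word lengthens its longest union of $k$ increasing subsequences. An exchange argument shows that this expectation is nondecreasing in $n$, so that it is bounded by its limit.

\section{Minimax Optimality}

\subsection{The minimax risk at a given spectrum}

Throughout this section we assume $\Delta>0$. We compare Keyl's estimator with competitors that are told the spectrum.

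\begin{defn}
The minimax risks at the spectrum $\alpha$ are
\[
\cL_n^*(\alpha)=\inf_{\tilde P}\sup_\rho E\cL(\tilde P),
\qquad
\cR_n^*(\alpha)=\inf_{\tilde P}\sup_\rho E\cR(\tilde P).
\]
The supremum is over all states with spectrum $\alpha$, and the infimum is over all estimators based on $n$ copies.
\end{defn}

\noindent For $i\le k<j$, define
\[
v_{ij}=\frac{\alpha_i}{n(\alpha_i-\alpha_j)^2},\qquad V_n=\sum_{i\le k<j}v_{ij},
\]
and let $\kappa_n$ be the largest row or column sum of the matrix $(v_{ij})$. One may view $v_{ij}$ as the weight that moves from $\gamma_i$ to $\gamma_j$. No eigenvector can lose or receive more than one unit of weight, which suggests the truncation
\begin{equation}\label{cut}
C_n=\min_{0\le r\le k}\Big\{k-r+\sum_{j>k}\min\Big(1,\sum_{i\le r}v_{ij}\Big)\Big\}.
\end{equation}
Equivalently,
\begin{equation}\label{flow}
C_n=\max\Big\{\sum_{i\le k<j}\phi_{ij}:\ 0\le\phi_{ij}\le v_{ij},\ \sum_j\phi_{ij}\le1,\ \sum_i\phi_{ij}\le1\Big\}.
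\end{equation}
Indeed, by the max-flow min-cut theorem, the maximum in (\ref{flow}) is the minimum over $S\subset\{1,\ldots,k\}$ of $k-|S|+\sum_{j>k}\min(1,\sum_{i\in S}v_{ij})$. Since $v_{ij}$ is nondecreasing in $i$, the best set of size $r$ is $\{1,\ldots,r\}$.

\subsection{Optimality of Keyl's estimator}

We can now state our main result.

\begin{thm}\label{thm.main}
For all $n\ge1$, $1\le k<d$, and every spectrum with $\Delta>0$,
\begin{enumerate}
\item[(i)] $\displaystyle \frac{C_n}4\le\cL_n^*(\alpha)\le E\cL(\hat P_k)\le C_n$,
\item[(ii)] $\displaystyle \frac{V_n}{1+4\kappa_n}\le\cL_n^*(\alpha)\le E\cL(\hat P_k)\le\frac n{n+1}V_n$,
\item[(iii)] $\displaystyle \frac{b}{n+4b/\Delta}\le\cR_n^*(\alpha)\le E\cR(\hat P_k)\le\frac b{n+1}$.
\end{enumerate}
The lower bounds also hold for the risk averaged over a Haar-distributed eigenbasis.
\end{thm}

\noindent We add three comments.
\begin{itemize}
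\item Part (i) holds however small the gap is. It shows that knowledge of the spectrum can reduce the subspace risk by a factor of at most $4$.
\item Part (ii) gives $\cL_n^*(\alpha)=\{1+o(1)\}V_n$ along any sequence of problems with $\kappa_n\to0$. Here $d$, $k$ and $\alpha$ may vary with $n$ in an arbitrary way, and $V_n$ may diverge.
\item Part (iii) gives the sharp constant for the excess loss whenever $b/n=o(\Delta)$.
\end{itemize}

\begin{rmk}
For classical Gaussian PCA, Wahl (2021) combines equivariance with an information inequality and obtains lower bounds in terms of doubly substochastic matrices, as in (\ref{flow}). Our lower bound follows that plan. The information inequality that gives the sharp quantum constant is the one based on the right logarithmic derivative (Yuen and Lax, 1973). We prove the version that we need in the Appendix.
\end{rmk}

\subsection{The case of a single eigenvector}

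When $k=1$, the loss $\cL$ is the infidelity between the estimate and the leading eigenvector, and $\kappa_n=V_n$. Theorem~\ref{thm.main}(ii) then takes the following form.

\begin{thm}\label{thm.one}
Let $k=1$, $\alpha_1>\alpha_2$, and $\tau=\sum_{j>1}\alpha_1/(\alpha_1-\alpha_j)^2$. Then
\[
\frac{\tau}{n+4\tau}\le\cL_n^*(\alpha)\le E\cL(\hat P_1)\le\frac{\tau}{n+1}.
\]
Hence the least number of copies that gives expected infidelity at most $\varepsilon\in(0,1)$ lies between $(1-4\varepsilon)\tau/\varepsilon$ and $\tau/\varepsilon$.
\end{thm}

\noindent Since $\alpha_1/(\alpha_1-\alpha_j)^2\le1/\alpha_1+2\alpha_j/(\alpha_1-\alpha_j)^2$, we have
\[
\tau\le\frac{d-1}{\alpha_1}+\frac{2\eta}{\Delta^2}.
\]
Thus the costs of a large dimension and of a small gap add. For example, if $\alpha=(\frac{1+\Delta}2,\frac{1-\Delta}2,0,\ldots,0)$, then $\tau$ is of order $d+\Delta^{-2}$. Combining the Davis--Kahan inequality with the $O(d/n)$ squared Frobenius error of full tomography (O'Donnell and Wright, 2016) would give the product $d\Delta^{-2}$ instead.

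\section{Application to Low-Rank Approximation}

\subsection{Approximation in fidelity and Hellinger distance}

We now drop the gap assumption and ask for a rank-$k$ approximation of $\rho$ itself. Define the fidelity and the squared Hellinger distance by
\[
F(\rho,\sigma)=\|\sqrt\rho\sqrt\sigma\|_1^2,\qquad H^2(\rho,\sigma)=\|\sqrt\rho-\sqrt\sigma\|_F^2 .
\]
The largest fidelity over states of rank at most $k$ is $1-\eta$, and the smallest value of $H^2$ over positive semidefinite matrices of rank at most $k$ is $\eta$.

Our procedure has two stages. Half of the copies are used to obtain $\hat P_k$. The other half are projected onto the range of $\hat P_k$, and the projected state is estimated by the method of Pelecanos, Spilecki, Tang and Wright (2025).

\begin{thm}\label{thm.fid}
For $n\ge2$, there is a measurement on $\rho^{\otimes n}$ that returns a state $\hat\sigma$ of rank at most $k$ and a number $\hat p\in[0,1]$ such that, for every $\rho$,
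\begin{align*}
EF(\rho,\hat\sigma)&\ge1-\eta-\frac{2kd}n-3k\sqrt{\frac\eta n},\\
EH^2(\rho,\hat p\,\hat\sigma)&\le\eta+\frac{12kd}n+15k\sqrt{\frac\eta n}.
\end{align*}
\end{thm}

\noindent The second inequality is (\ref{ow}) without the factor $L$.

\subsection{The optimal number of copies}

Applying Theorem~\ref{thm.main} to a spectrum with a barely resolvable gap gives a matching lower bound.

\begin{thm}\label{thm.lower}
Let $k\le d/2$ and $\eta_0\in[0,1]$, with $\eta_0\ge1/2$ if $k=1$. Put
\[
r_n=\min\Big\{1,\ \frac{k(d-k)}n+k\sqrt{\frac{\eta_0}n}\Big\}.
\]
For every estimator $\tilde P$, there is a state with $\eta\le\eta_0$ under which
\[
\Pr\big\{\cR(\tilde P)\ge r_n/64\big\}\ge1/15 .
\]
The same holds for $1-\eta-F(\rho,\tilde\sigma)$ when the outcome $\tilde\sigma$ is a state of rank at most $k$, and for $H^2(\rho,\tilde\sigma)-\eta$ when it is a positive semidefinite matrix of rank at most $k$.
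\end{thm}

\noindent All three excess errors are nonnegative, so Markov's inequality applies to (\ref{excess.gapfree}) and to Theorem~\ref{thm.fid}. Under the conditions of Theorem~\ref{thm.lower} and for $0<\varepsilon<1/64$, it follows that
\[
n=\Theta\Big(\frac{kd}{\varepsilon}+\frac{k^2\eta_0}{\varepsilon^2}\Big)
\]
copies are necessary and sufficient to make any one of them at most $\varepsilon$ with probability $0.95$, for all states with $\eta\le\eta_0$. The case $\eta_0=0$ is the known rate of rank-$k$ tomography. The case $\eta_0=1$ gives the rate $kd/\varepsilon+k^2/\varepsilon^2$ when nothing is assumed about the state.

\begin{rmk}
Some condition on $\eta_0$ is needed when $k=1$. If $\eta\le1/4$, then $b\le3(d-1)/2$, and Theorem~\ref{thm.excess} shows that the term of order $n^{-1/2}$ is absent.
\end{rmk}

\section{Concluding Discussions}

We have determined the risk of estimating a leading eigenspace of a quantum state at every spectrum. The first-order asymptotic expressions for the subspace loss and the excess loss turn out to be upper bounds at every sample size, and a single measurement attains them for all $k$ at once.

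Several questions are left open. The factor $4$ in Theorem~\ref{thm.main}(i) has not been optimized. For the excess loss, our bounds match at a given spectrum when $b/n=O(\Delta)$, and in the worst case over the classes of Theorem~\ref{thm.lower}, but we have no analogue of $C_n$ that covers every spectrum. Our upper bounds are in expectation, so they do not give the optimal dependence on a small failure probability. Finally, Keyl's measurement acts jointly on all copies, and it would be of interest to find the corresponding formula when only a few copies can be measured together.

\section*{References}
\begin{description}
\item Fulton, W. (1997). {\it Young Tableaux}. Cambridge University Press.

\item Goodman, R. and Wallach, N. R. (2009). {\it Symmetry, Representations, and Invariants}. Springer.

\item Greene, C. (1974). An extension of Schensted's theorem. {\it Advances in Mathematics}, 14, 254--265.

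\item Haah, J., Harrow, A. W., Ji, Z., Wu, X. and Yu, N. (2017). Sample-optimal tomography of quantum states. {\it IEEE Transactions on Information Theory}, 63, 5628--5641.

\item Hayashi, M. (1998). Asymptotic estimation theory for a finite-dimensional pure state model. {\it Journal of Physics A}, 31, 4633--4655.

\item Kahn, J. and Gu\c{t}\u{a}, M. (2009). Local asymptotic normality for finite dimensional quantum systems. {\it Communications in Mathematical Physics}, 289, 597--652.

\item Keyl, M. (2006). Quantum state estimation and large deviations. {\it Reviews in Mathematical Physics}, 18, 19--60.

\item Li, Z., Theil, E., Harrow, A. W. and Chuang, I. (2026). Quantum purity amplification for arbitrary eigenstates and multiple outputs. arXiv:2605.21570.

\item O'Donnell, R. and Wright, J. (2016). Efficient quantum tomography. {\it Proceedings of the 48th ACM Symposium on Theory of Computing}. arXiv:1508.01907.

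\item O'Donnell, R. and Wright, J. (2017). Efficient quantum tomography II. {\it Proceedings of the 49th ACM Symposium on Theory of Computing}. arXiv:1612.00034.

\item Pelecanos, A., Spilecki, J., Tang, E. and Wright, J. (2025). Mixed state tomography reduces to pure state tomography. arXiv:2511.15806.

\item Pelecanos, A., Spilecki, J., Tang, E. and Wright, J. (2026). The Keyl--Werner algorithm is not optimal for spectrum estimation. arXiv:2607.27117.

\item Pelecanos, A., Spilecki, J. and Wright, J. (2025). The debiased Keyl's algorithm: a new unbiased estimator for full state tomography. arXiv:2510.07788.

\item Scharnhorst, T., Spilecki, J. and Wright, J. (2026). Nonasymptotic bounds for quantum purity amplification. arXiv:2605.27262.

\item Tang, E., Wright, J. and Zhandry, M. (2025). Conjugate queries can help. arXiv:2510.07622.

\item Wahl, M. (2021). Van Trees inequality, group equivariance, and estimation of principal subspaces. arXiv:2107.08723.

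\item Yuen, H. (2023). An improved sample complexity lower bound for (fidelity) quantum state tomography. {\it Quantum}, 7, 890.

\item Yuen, H. P. and Lax, M. (1973). Multiple-parameter quantum estimation and measurement of nonselfadjoint observables. {\it IEEE Transactions on Information Theory}, 19, 740--750.
\end{description}

\appendix
\section{Appendix: Proofs}

Put $N=n+1$. We write $e_i$ for the standard basis vectors and $E_{ij}=e_ie_j^*$. Keyl's measurement is unitarily covariant, so its risks depend on $\rho$ only through $\alpha$, and we may take $\rho=\diag(\alpha)$. For a rank-$k$ projector $P$, we have $\cL(P)=\sum_{i\le k}(1-P_{ii})=\sum_{j>k}P_{jj}$. Hence, for any $c\in[\alpha_{k+1},\alpha_k]$,
\begin{equation}\label{regret}
\cR(P)=\sum_{i\le k}(\alpha_i-c)(1-P_{ii})+\sum_{j>k}(c-\alpha_j)P_{jj}\ \ge\ \Delta\,\cL(P).
\end{equation}

\subsection{The first moment of Keyl's projector}

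Define an operator on $(\C^d)^{\otimes N}$ by
\[
\Omega=\sum_{\lambda\vdash n}\int M(\lambda,dU)\otimes UJ_kU^* ,
\]
so that $E\,\tr(A\hat P_k)=\tr\{(\rho^{\otimes n}\otimes A)\Omega\}$ for every matrix $A$. By Pieri's rule, $\cQ_\lambda\otimes\C^d=\bigoplus_i\cQ_{\lambda+e_i}$. Here and below, terms in which $\lambda+e_i$ is not a partition are omitted. Let $\Pi_{\lambda,i}$ be the projector onto the subspace $\cP_\lambda\otimes\cQ_{\lambda+e_i}$ of $(\C^d)^{\otimes N}$. For $\mu\vdash N$ and $i\le k$, put $\ell_j=\mu_j+d-j$ and
\[
u_i(\mu)=\prod_{j\le k,\ j\ne i}\Big(1-\frac1{\ell_i-\ell_j}\Big),
\qquad
w_i(\mu)=\prod_{j>k}\Big(1-\frac1{\ell_i-\ell_j}\Big).
\]
The $\ell_j$ are strictly decreasing integers, so $u_i\ge0$ and $0\le w_i\le1$.

The next lemma is an operator form of an integration formula of O'Donnell and Wright (2016). See Pelecanos, Spilecki and Wright (2025) for related computations.

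\begin{lem}\label{lem.omega}
$\Omega=\sum_{\lambda\vdash n}\sum_{i\le k}w_i(\lambda+e_i)\,\Pi_{\lambda,i}$.
\end{lem}

\begin{proof}
Fix $\lambda$, and let $R_i$ be the projector of $\cQ_\lambda\otimes\C^d$ onto $\cQ_{\lambda+e_i}$. The summands are pairwise inequivalent. By Schur's lemma, the $\lambda$-term of $\Omega$ is therefore $\sum_ic_i\Pi_{\lambda,i}$, where
\[
c_i=\frac{D_\lambda}{D_{\lambda+e_i}}\,\tr\{R_i(\xi_\lambda\xi_\lambda^*\otimes J_k)\}.
\]
Let $U(k)$ act on the first $k$ coordinates, and let $W\subset\cQ_\lambda$ be the $U(k)$-module generated by $\xi_\lambda$. It is irreducible with highest weight $\lambda'=(\lambda_1,\ldots,\lambda_k)$. Write $D'$ for dimensions of irreducible $U(k)$-modules, and $\Pi_W$ for the projector onto $W$. Both $R_i$ and $J_k$ commute with $U(k)$, so averaging over $U(k)$ gives
\[
\tr\{R_i(\xi_\lambda\xi_\lambda^*\otimes J_k)\}=\tr\{R_i(\Pi_W\otimes J_k)\}/D'_{\lambda'} .
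\]

The weights of $W$ agree with $\lambda$ in all coordinates beyond $k$, and every weight $\nu$ of $\cQ_\lambda$ satisfies $\nu_{\le l}\le\lambda_{\le l}$ for all $l$. Hence the raising operators $E_{l,l+1}$ with $l\ge k$ annihilate $W$. They also annihilate $\C^k$, and thus $W\otimes\C^k$. By Pieri's rule for $U(k)$, the latter space is the sum of irreducible modules of highest weights $\lambda'+e_i$, $i\le k$. The highest weight vector of the $i$th module is annihilated by every $E_{l,l+1}$ and has weight $\lambda+e_i$, so this module lies in $\cQ_{\lambda+e_i}$.

It follows that $\tr\{R_i(\Pi_W\otimes J_k)\}$ equals $D'_{\lambda'+e_i}$ for $i\le k$ and vanishes for $i>k$. For $i\le k$ and $\mu=\lambda+e_i$, formula (\ref{dims}) gives $D_\lambda/D_\mu=u_i(\mu)w_i(\mu)$ and $D'_{\lambda'}/D'_{\lambda'+e_i}=u_i(\mu)$. Thus $c_i=w_i(\mu)$.
\end{proof}

Let $\Lambda_n=\sum_{\lambda\vdash n}\lambda_{\le k}\Pi_\lambda$. Then $G_n(z)=\tr\{\diag(z)^{\otimes n}\Lambda_n\}$, which is a homogeneous symmetric polynomial of degree $n$ in $z$. The range of $\Pi_{\lambda,i}$ is contained in those of $\Pi_{\lambda+e_i}$ and $\Pi_\lambda\otimes I$. By Lemma~\ref{lem.omega},
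\begin{equation}\label{domination}
\Omega\ \preceq\ \sum_{\lambda\vdash n}\sum_{i\le k}\Pi_{\lambda,i}=\Lambda_N-\Lambda_n\otimes I .
\end{equation}

\subsection{Proof of Theorem~\ref{thm.excess}}

Let $\mu\vdash N$ have probabilities $f_\mu s_\mu(\alpha)$. With the convention $w_i^0=1$, define
\[
m_r=\frac1N\,E\sum_{i\le k}\ell_i\,u_i(\mu)\,w_i(\mu)^r,\qquad r=0,1,2 .
\]
By (\ref{dims}), $f_{\mu-e_i}/f_\mu=\ell_iu_iw_i/N$ for $i\le k$. If $\mu-e_i$ is not a partition, then $\ell_i-\ell_{i+1}=1$ and the right-hand side vanishes. Since $\tr(\rho^{\otimes N}\Pi_{\lambda,i})=f_\lambda s_{\lambda+e_i}(\alpha)$, Lemma~\ref{lem.omega}, the identity in (\ref{domination}), and Theorem~\ref{thm.ow}(i) give
\[
m_2=E\,\tr(\rho\hat P_k),\qquad m_1=G_N(\alpha)-G_n(\alpha)\ge\alpha_{\le k}.
\]
To compute $m_0$, compare the coefficients of $z^{-2}$ at infinity in the partial fraction expansion
\[
\prod_{i\le k}\Big(1-\frac1{z-\ell_i}\Big)=1-\sum_{i\le k}\frac{u_i}{z-\ell_i}.
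\]
This gives $\sum_{i\le k}\ell_iu_i=\sum_{i\le k}\ell_i-\binom k2=\mu_{\le k}+k(d-k)$, so $m_0=\alpha_{\le k}+b_n/N$. The weights $\ell_iu_i$ are nonnegative, and the Cauchy--Schwarz inequality yields
\[
E\,\tr(\rho\hat P_k)\ge\frac{m_1^2}{m_0}\ge\frac{\alpha_{\le k}^2}{\alpha_{\le k}+b_n/N}.
\]
This proves (\ref{excess.main}). If $\Delta>0$, then $b_n\le k(d-k)+\cE_\infty(\alpha)=b$.

For (\ref{excess.gapfree}), we show that $\cE_N(\alpha)\le2k\sqrt{N\eta}$ by opening a gap, as in O'Donnell and Wright (2017). Put $t=\sqrt{\eta/N}$. If $kt\ge\eta$, the trivial bound $\cE_N(\alpha)\le N\eta\le Nkt$ suffices. Otherwise, let $\beta_i=\alpha_i+t$ for $i\le k$ and $\beta_j=(1-kt/\eta)\alpha_j$ for $j>k$. This is a sorted probability vector that majorizes $\alpha$. By Theorem~\ref{thm.ow},
\[
\cE_N(\alpha)\le Nkt+\cE_\infty(\beta)\le Nkt+k\eta/t=2k\sqrt{N\eta}.
\]
This completes the proof. \qed

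\subsection{Proof of Theorem~\ref{thm.leak}}

Fix $j>k$. For $q\ge1$ and a probability vector $\alpha$, define
\[
T_q(\alpha)=\partial_jG_q(\alpha)-qG_{q-1}(\alpha),\qquad G_0=0 .
\]
The operator $\Lambda_N$ commutes with permutations of the tensor factors, so $\tr\{(\rho^{\otimes n}\otimes E_{jj})\Lambda_N\}=\partial_jG_N(\alpha)/N$. By (\ref{domination}),
\begin{equation}\label{toT}
E(\hat P_k)_{jj}\le T_N(\alpha)/N .
\end{equation}

\medskip\noindent{\it Step 1: an exchange inequality.}
Order the alphabet $\{1,\ldots,d\}$ so that $j$ is the smallest letter. For a word $X$, let $g(X)$ be the largest total length of $k$ disjoint weakly increasing subsequences, which may be empty.

\begin{lem}\label{lem.exchange}
For all words $A$, $B$ and every letter $c$,
\[
g(AjB)+g(ABc)\le g(AjBc)+g(AB).
\]
\end{lem}

\begin{proof}
We work with the positions of $X=AjBc$, and call the position of the displayed $j$ marked. Let $S_1$ and $S_2$ be the sets of positions used by optimal families for $AjB$ and for $ABc$, respectively. Give position $t$ the weight $m(t)=1_{S_1}(t)+1_{S_2}(t)$. Write $t\succ t'$ if $t<t'$ and $X_t>X_{t'}$. This is a strict partial order. A chain meets a weakly increasing subsequence at most once, so every chain has weight at most $2k$.

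Let $h(t)$ be the largest weight of a chain, possibly empty, lying strictly below $t$. Assign to $t$ the $m(t)$ labels $h(t)+1,\ldots,h(t)+m(t)$. All labels lie in $\{1,\ldots,2k\}$. If $t\succ t'$, then $h(t)\ge h(t')+m(t')$, so $t$ and $t'$ share no label. The positions carrying any given label therefore form a weakly increasing subsequence.

Since $m(t)\le2$, a position has at most one odd label and at most one even label. Thus the odd labels and the even labels each define $k$ disjoint weakly increasing subsequences, and the two families have total length $|S_1|+|S_2|$. Both the marked position and the last position have $h=0$ and $m\le1$, so neither has an even label. The even family is therefore contained in $AB$, and the odd family in $AjBc$.
\end{proof}

\noindent{\it Step 2: $T_q$ is nondecreasing in $q$.}
By the RSK correspondence and the theorem of Greene (1974),
\[
G_q(z)=\sum_{X\in\{1,\ldots,d\}^q}g(X)\,z_{X_1}\cdots z_{X_q}.
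\]
This holds for our ordering of the alphabet, because Schur polynomials are symmetric. Let $X_1,X_2,\ldots$ be independent letters with distribution $\alpha$. Differentiating gives
\[
T_q(\alpha)=\sum_{s=0}^{q-1}E\big\{g(X_1\cdots X_s\,j\,X_{s+1}\cdots X_{q-1})-g(X_1\cdots X_{q-1})\big\}.
\]
When $q$ is replaced by $q+1$, none of these terms decreases, by Lemma~\ref{lem.exchange} with $c=X_q$. The new term $s=q$ is nonnegative. Hence $T_{q+1}(\alpha)\ge T_q(\alpha)$.

\medskip\noindent{\it Step 3: passage to the limit.}
Suppose first that $\alpha_1>\cdots>\alpha_d>0$. Let $\alpha^t=(\alpha+te_j)/(1+t)$, and take $\varepsilon>0$ so small that $\alpha^t$ has strictly decreasing entries for $0\le t\le\varepsilon$. We have $(1+t)\,d\alpha^t/dt=e_j-\alpha^t$. By Euler's identity for $G_q$,
\begin{align*}
(1+t)\frac{d}{dt}\cE_q(\alpha^t)
&=\partial_jG_q(\alpha^t)-qG_q(\alpha^t)+q\alpha^t_{\le k}\\
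&=T_q(\alpha^t)-q\{\cE_q(\alpha^t)-\cE_{q-1}(\alpha^t)\}.
\end{align*}
Put $a_q=\int_0^\varepsilon\{\cE_q(\alpha^t)-\cE_{q-1}(\alpha^t)\}(1+t)^{-1}dt$. Integrating and using Step~2, we obtain, for every $q\ge N$,
\[
\int_0^\varepsilon\frac{T_N(\alpha^t)}{1+t}\,dt\le\cE_q(\alpha^\varepsilon)-\cE_q(\alpha)+qa_q .
\]
By Theorem~\ref{thm.ow}(i), $a_q\ge0$ and $\sum_qa_q\le\int_0^\varepsilon\cE_\infty(\alpha^t)\,dt<\infty$. Hence $qa_q\to0$ along a subsequence. Passing to the limit along it gives
\[
\int_0^\varepsilon\frac{T_N(\alpha^t)}{1+t}\,dt
\le\cE_\infty(\alpha^\varepsilon)-\cE_\infty(\alpha)
=\sum_{i\le k}\Big(\frac{\alpha_j+\varepsilon}{\alpha_i-\alpha_j-\varepsilon}-\frac{\alpha_j}{\alpha_i-\alpha_j}\Big).
\]
Divide by $\varepsilon$ and let $\varepsilon\downarrow0$ to get $T_N(\alpha)\le\sum_{i\le k}\alpha_i/(\alpha_i-\alpha_j)^2$. Since $T_N$ is a polynomial, this extends by continuity to every sorted $\alpha$ with $\alpha_j<\alpha_k$. The theorem follows from (\ref{toT}). \qed

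\subsection{Proof of Theorem~\ref{thm.main}}

\noindent{\it Upper bounds.}
Those in (ii) and (iii) follow from Theorems~\ref{thm.leak} and~\ref{thm.excess}. For $0\le r\le k$, with $\hat P_0=0$, the matrix $\hat P_k-\hat P_r$ is a projector of rank $k-r$. Hence
\[
\cL(\hat P_k)\le k-r+\sum_{j>k}(\hat P_r)_{jj}.
\]
Theorem~\ref{thm.leak}, applied with $r$ in place of $k$, gives $E(\hat P_r)_{jj}\le\min(1,\sum_{i\le r}v_{ij})$. Minimizing over $r$ proves $E\cL(\hat P_k)\le C_n$.

\medskip\noindent{\it An information inequality.}
Given any estimator, draw a Haar unitary $U$, apply the estimator to $(U\rho U^*)^{\otimes n}$, and conjugate its outcome by $U^*$. The resulting estimator is covariant, and its risk at every state with spectrum $\alpha$ is the Haar average of the original risk. It therefore suffices to consider a covariant estimator $\tilde P$, with POVM $\tilde M$, at $\rho=\diag(\alpha)$.

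The mean $\Phi(\rho)=E_\rho\tilde P$ satisfies $\Phi(U\rho U^*)=U\Phi(\rho)U^*$. Taking $U$ diagonal shows that $\Phi(\rho)=\diag(\pi_1,\ldots,\pi_d)$ for some $\pi_i\in[0,1]$. Fix $i\le k<j$, and put $Y=\int P_{ij}\,\tilde M(dP)$. For a matrix $A$, let $A^{(n)}$ be the sum of the actions of $A$ on the $n$ tensor factors. Differentiating the covariance relation at $U=I$ gives
\[
\tr\big\{[A^{(n)},\rho^{\otimes n}]\,Y\big\}=[A,\Phi(\rho)]_{ij}
\]
for anti-Hermitian $A$, and hence for all $A$ by complex linearity. Take $A=E_{ij}$. Then $[A,\rho]=\alpha_i^{-1}(\alpha_j-\alpha_i)\rho A$, so that
\[
\pi_i-\pi_j=\frac{\alpha_i-\alpha_j}{\alpha_i}\,\tr\big(\rho^{\otimes n}A^{(n)}Y\big).
\]
Since $\tr(\rho A)=0$, we have $\tr\{\rho^{\otimes n}A^{(n)}(A^{(n)})^*\}=n\alpha_i$. Expanding
\[
\int(P_{ij}I-Y)^*\,\tilde M(dP)\,(P_{ij}I-Y)\succeq0
\]
gives $\tr(\rho^{\otimes n}Y^*Y)\le E|\tilde P_{ij}|^2$. The Cauchy--Schwarz inequality now yields
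\begin{equation}\label{info}
E|\tilde P_{ij}|^2\ge v_{ij}(\pi_i-\pi_j)^2=v_{ij}(1-x_i-y_j)^2,
\end{equation}
where $x_i=1-\pi_i$ and $y_j=\pi_j$.

\medskip\noindent{\it Lower bounds.}
Let $R=E\cL(\tilde P)=\sum_{i\le k}x_i=\sum_{j>k}y_j$. A projector satisfies $\sum_{s\ne r}|P_{rs}|^2=P_{rr}(1-P_{rr})$ for each $r$. Therefore
\begin{equation}\label{rows}
\sum_{j>k}E|\tilde P_{ij}|^2\le x_i,\qquad \sum_{i\le k}E|\tilde P_{ij}|^2\le y_j .
\end{equation}
By (\ref{info}) and (\ref{rows}), $R\ge\sum_{i\le k<j}v_{ij}(1-x_i-y_j)^2$.

For (i), let $\phi$ attain the maximum in (\ref{flow}). Then $\sum\phi_{ij}(1-x_i-y_j)\ge C_n-2R$, and the Cauchy--Schwarz inequality gives
\[
R\ge\sum_{i\le k<j}\phi_{ij}(1-x_i-y_j)^2\ge\frac{\{\max(C_n-2R,0)\}^2}{C_n}.
\]
If $R<C_n/4$, the right-hand side exceeds $C_n/4$, which is a contradiction.

For (ii), use $(1-x_i-y_j)^2\ge1-2x_i-2y_j$ to obtain $R\ge V_n-4\kappa_nR$.

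For (iii), note that $x_i,y_j\le R$ and $\sum(\alpha_i-\alpha_j)v_{ij}=b/n$. By (\ref{regret}), (\ref{rows}) and (\ref{info}),
\[
E\cR(\tilde P)\ge\sum_{i\le k<j}(\alpha_i-\alpha_j)E|\tilde P_{ij}|^2
\ge\frac bn(1-4R)\ge\frac bn\Big\{1-\frac{4E\cR(\tilde P)}{\Delta}\Big\}.
\]
Rearranging completes the proof. \qed

\subsection{Proof of Theorem~\ref{thm.fid}}

\noindent{\it Estimation within a known subspace.}
We use the random purification theorem of Tang, Wright and Zhandry (2025). It states that, for each $m\ge1$, there is a quantum channel that maps $\sigma^{\otimes m}$ to $E(\psi\psi^*)^{\otimes m}$ for every state $\sigma$ on $\C^k$, where $\psi\in\C^k\otimes\C^k$ is a uniformly random purification of $\sigma$.

Following Pelecanos, Spilecki, Tang and Wright (2025), apply this channel, estimate $\psi$, and let $\hat\sigma$ be the partial trace of the estimate. For $k\ge2$, (\ref{excess.main}) with rank one in dimension $k^2$ shows that $\psi$ can be estimated with expected infidelity at most $(k^2-1)/(m+k^2)$. Partial trace does not decrease fidelity, so
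\begin{equation}\label{second}
1-EF(\sigma,\hat\sigma)\le\frac{k^2-1}{m+1}.
\end{equation}
If $m=0$ or $k=1$, any state $\hat\sigma$ on $\C^k$ satisfies (\ref{second}).

\medskip\noindent{\it The procedure and its fidelity.}
Let $n_1=\lfloor n/2\rfloor$, so that $n_1\ge1$ and $n_1+1\ge n/2$. Obtain $P=\hat P_k$ from $n_1$ copies, and put $p=\tr(\rho P)=1-\eta-\cR(P)$. Almost surely $p>0$, because $U$ has a density with respect to Haar measure. Measure each of $n_1$ further copies with $\{P,I-P\}$. Given $P$, this produces $m\sim{\rm Binomial}(n_1,p)$ copies of $\sigma=P\rho P/p$. Apply the above estimator to them, and let $\hat p=m/n_1$.

Since $E\{(m+1)^{-1}\mid P\}\le\{(n_1+1)p\}^{-1}$, inequality (\ref{second}) gives
\begin{equation}\label{second2}
E\big[p\{1-F(\sigma,\hat\sigma)\}\big]\le\frac{k^2-1}{n_1+1}.
\end{equation}
As $\hat\sigma$ is supported in the range of $P$, we have $F(\rho,\hat\sigma)=pF(\sigma,\hat\sigma)$. By (\ref{excess.gapfree}) and (\ref{second2}),
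\[
EF(\rho,\hat\sigma)\ge1-\eta-\frac{kd}{n_1+1}-2k\sqrt{\frac{\eta}{n_1+1}},
\]
which implies the first claim.

\medskip\noindent{\it The Hellinger distance.}
Put $A=P\sqrt\rho\,P$ and $B=P\sqrt\rho\,(I-P)$. With $c$ as in (\ref{regret}), we have $(\sqrt{\alpha_r}-\sqrt{\alpha_s})^2\le|\alpha_r-c|+|\alpha_s-c|$. Thus
\begin{align*}
\|B\|_F^2=\tfrac12\big\|[P,\sqrt\rho]\big\|_F^2
&=\tfrac12\sum_{r\ne s}(\sqrt{\alpha_r}-\sqrt{\alpha_s})^2|P_{rs}|^2\\
&\le\sum_r|\alpha_r-c|\,P_{rr}(1-P_{rr})\le\cR(P).
\end{align*}
Moreover, $p\sigma=A^2+BB^*$. This has two consequences. First,
\[
\|\sqrt\rho-A\|_F^2=1-\tr(A^2)=1-p+\|B\|_F^2\le\eta+2\cR(P).
\]
Second, $\sqrt{p\sigma}\succeq A\succeq0$ by operator monotonicity of the square root, so
\[
\|\sqrt{p\sigma}-A\|_F^2\le\tr\{(\sqrt{p\sigma}-A)(\sqrt{p\sigma}+A)\}=\|B\|_F^2\le\cR(P).
\]
H\"older's inequality for Schatten norms, with exponents $(4,2,4)$, gives $F(\sigma,\hat\sigma)\le\|\sigma^{1/4}\hat\sigma^{1/4}\|_F^2=\tr(\sqrt\sigma\sqrt{\hat\sigma})$. Hence $H^2(\sigma,\hat\sigma)\le2\{1-F(\sigma,\hat\sigma)\}$. The matrix $\sqrt\rho-A$ is orthogonal to all matrices of the form $PZP$, and so
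\begin{align*}
H^2(\rho,\hat p\,\hat\sigma)&=\|\sqrt\rho-A\|_F^2+\big\|A-\sqrt{\hat p\,\hat\sigma}\big\|_F^2\\
&\le\eta+2\cR(P)+3\Big[\cR(P)+2p\{1-F(\sigma,\hat\sigma)\}+\big(\sqrt p-\sqrt{\hat p}\big)^2\Big].
\end{align*}
Finally, $E(\sqrt p-\sqrt{\hat p})^2\le E\{(p-\hat p)^2/p\}\le1/n_1\le2/(n_1+1)$. By (\ref{excess.gapfree}) and (\ref{second2}),
\[
EH^2(\rho,\hat p\,\hat\sigma)\le\eta+\frac{5k(d-k)+6k^2}{n_1+1}+10k\sqrt{\frac{\eta}{n_1+1}},
\]
which implies the second claim. \qed

\subsection{Proof of Theorem~\ref{thm.lower}}

Suppose that $\tilde\sigma$ is supported in the range of a rank-$k$ projector $\tilde P$. Then $H^2(\rho,\tilde\sigma)\ge\|\sqrt\rho\,(I-\tilde P)\|_F^2=\eta+\cR(\tilde P)$. If $\tilde\sigma$ is a state, then also $F(\rho,\tilde\sigma)\le\tr(\rho\tilde P)=1-\eta-\cR(\tilde P)$. It therefore suffices to prove the claim for $\cR$. Put $s=d-k\ge k$.

We first note a consequence of Theorem~\ref{thm.main}(i). If a spectrum has $C_n\ge k/2$, then some state with that spectrum has $E\cL(\tilde P)\ge k/8$. Since $\cL\le k$, this forces $\Pr\{\cL(\tilde P)\ge k/16\}\ge1/15$. By (\ref{regret}),
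\begin{equation}\label{prob}
\Pr\{\cR(\tilde P)\ge k\Delta/16\}\ge1/15 .
\end{equation}

\medskip\noindent{\it The case $k\ge2$.}
Let $\delta=r_n/(4k)$ and $\beta=\eta_0/(4s)$. Take
\[
\alpha_2=\cdots=\alpha_k=\beta+\delta,\qquad\alpha_{k+1}=\cdots=\alpha_d=\beta,
\]
and let $\alpha_1$ be the remaining weight. This spectrum is sorted, because $k(\beta+\delta)+s\beta\le3/4$. It has $\eta=\eta_0/4$ and $\Delta=\delta$. Since $\delta\le\frac12\max(s/n,\sqrt{\eta_0/n})$, we have $n\delta^2\le s(\beta+\delta)$. That is, $v_{ij}\ge1/s$ for $2\le i\le k<j$. Taking $\phi_{ij}=1/s$ for these pairs and $\phi_{1j}=0$ in (\ref{flow}) shows that $C_n\ge k-1\ge k/2$. Now (\ref{prob}) gives the claim.

\medskip\noindent{\it The case $k=1$.}
Here $r_n\le n^{-1/2}+\min(1,s/n)$. Suppose first that $n^{-1/2}\ge r_n/2$. Take $\alpha=(\frac{1+\delta}2,\frac{1-\delta}2,0,\ldots,0)$ with $\delta=(2n)^{-1/2}$. Then $\eta<1/2\le\eta_0$ and $v_{12}\ge1$, so $C_n=1$. Since $\delta/16\ge r_n/64$, the claim follows from (\ref{prob}).

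Otherwise, $\min(1,s/n)\ge r_n/2$, and $\varepsilon=r_n/64$ satisfies $\varepsilon\le s/\{16(n+s)\}$. We use the usual volume argument for pure states. Let $\rho=\psi\psi^*$, with $\psi$ uniform on the unit sphere. For a fixed rank-one projector $P$, the event $\cR(P)<\varepsilon$ has probability $\varepsilon^s$. Moreover, $\rho^{\otimes n}$ is dominated by the projector onto the symmetric subspace, whose dimension is $\binom{n+s}s$. For any POVM, the average over $\psi$ of $\Pr\{\cR(\tilde P)<\varepsilon\}$ is therefore at most
\[
\binom{n+s}{s}\varepsilon^s\le\Big\{\frac{e(n+s)\varepsilon}{s}\Big\}^s\le\frac e{16}<\frac{14}{15}.
\]
Some pure state thus has the required property. \qed

\end{document}
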